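\documentclass[11pt]{article}
\usepackage{amsmath, amsfonts, amsthm, amssymb}

\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{conjecture}[lemma]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\def\R{\mathbb{R}}
\def\N{\mathbb{N}}
\def\Z{\mathbb{Z}}
\def\a{\mathbf{a}}
\def\b{\mathbf{b}}
\def\I{\mathcal{I}}

\title{Intervals in sums and projections of self-similar sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
In the absence of an arithmetic resonance, a sum or a projection of self-similar sets should contain an interval as soon as its expected dimension exceeds one. We prove statements of this form at the sharp threshold, with no exceptional parameters and no separation or Diophantine assumptions. If $X\subseteq\R$ is self-similar, has two multiplicatively independent contraction ratios, and satisfies $\dim_HX>1/2$, then $X+tX$ contains an interval for every $t\neq0$. This proves Palis's conjecture on affine Cantor sets for these pairs. If $X\subseteq\R^2$ is self-similar, $\dim_HX>1$, and its orthogonal parts generate a dense subgroup of $O(2)$, then every projection of $X$ contains an interval. Both results extend to $C^1$ images. We also show that when the similarity dimension exceeds one, an orientation preserving iterated function system on $\R$ has an attractor with non-empty interior for an open and dense set of translation parameters.
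\end{abstract}

\section{Introduction}
An iterated function system, or IFS, on $\R^k$ is a finite family $\Phi=\{\phi_i(x)=r_iO_ix+a_i\}_{i\in\I}$, where $0<r_i<1$ and $O_i$ is orthogonal. Its self-similar set is the unique non-empty compact set $X$ with $X=\bigcup_{i}\phi_i(X)$. For a word $\a\in\I^n$ we write $\phi_\a$ for the corresponding composition, $r_\a$ for its ratio, and $O_\a$ for its orthogonal part. We let $G_\Phi$ be the group generated by the $O_i$. We call $\Phi$ \emph{incommensurable} if $\log r_i/\log r_j$ is irrational for some $i,j$.

On the line, the dimension of $X$ is now understood. Hochman \cite{Hoc} showed that it takes its expected value unless cylinders are super-exponentially close. Baker \cite{Bak}, and B\'ar\'any and K\"aenm\"aki \cite{BK}, showed that such closeness can occur without exact overlaps. Kittle and Kogler \cite{KK}, and independently OpenAI \cite{OAI}, recently proved that only exact overlaps can lower the dimension.

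Finer properties are much more sensitive to Liouville-type parameters like those used in \cite{Bak}. There are natural families of self-similar measures, of convolutions, and of projections, in which the expected dimension exceeds one and yet the measure is singular for a residual set of parameters \cite{SV,NPS,Rap}. This paper concerns the corresponding problem for sets, namely when they contain an interval. The best known prediction is due to Palis \cite{Pal}. It applies in particular to self-similar sets whose pieces have disjoint convex hulls.

\begin{conjecture}\label{Palis}
If $X,Y\subseteq\R$ are affine Cantor sets, then $X+Y$ either has zero Lebesgue measure or contains an interval.
\end{conjecture}

The sum has measure zero when $\dim_HX+\dim_HY<1$, so the main problem is to find intervals when $\dim_HX+\dim_HY>1$. At the level of dimension, an irrationality assumption removes all exceptional parameters.

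\begin{thm}[Peres and Shmerkin \cite{PS}]\label{dimension}
Let $X$ be the self-similar set of $\Phi$.
\begin{itemize}
\item If $\Phi$ is an incommensurable IFS on $\R$, then $\dim_H(X+tX)=\min\{2\dim_HX,1\}$ for every $t\neq0$.
\item If $\Phi$ is an IFS on $\R^2$ and $G_\Phi$ is infinite, then every orthogonal projection of $X$ to a line has dimension $\min\{\dim_HX,1\}$.
\end{itemize}
\end{thm}

Hochman and Shmerkin \cite{HS} proved similar results for measures and for $C^1$ images. Much less is known about intervals. The gap lemma of Newhouse \cite{New} requires large thickness, and the results of Feng and Wu \cite{FW} require many summands. Moreira and Yoccoz \cite{MY} reached the sharp threshold for generic non-linear Cantor sets, and Takahashi \cite{Tak} did so for self-similar sets. Both arguments perturb the sets. For fixed self-similar sets, Shmerkin and Solomyak \cite{SS} obtained positive measure outside a small set of parameters. Jin and Sahlsten \cite{JS} obtained positive measure for every projection of a planar self-similar set, provided its rotations are Diophantine with exponent $\tau$ and its dimension exceeds $1+2\tau$.

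Our main results give intervals for every parameter. No separation condition is assumed in either of them. When a function is only defined near a point, its image of a set means the image of the part lying in its domain.

\begin{thm}\label{sums}
Let $X$ be the self-similar set of an incommensurable IFS on $\R$, and suppose that $k\dim_HX>1$. Then
$$t_1X+\cdots+t_kX$$
contains an interval for all non-zero $t_1,\ldots,t_k\in\R$. More generally, $F(X^k)$ contains an interval whenever $F$ is a real valued function which is $C^1$ near some $x\in X^k$ and all partial derivatives of $F$ at $x$ are non-zero.
\end{thm}

\begin{thm}\label{projections}
Let $X$ be the self-similar set of an IFS $\Phi$ on $\R^2$. Suppose that $G_\Phi$ is dense in $O(2)$ and $\dim_HX>1$. Then every orthogonal projection of $X$ to a line contains an interval. More generally, $F(X)$ contains an interval whenever $F$ is a real valued function which is $C^1$ near some $x\in X$ and $DF(x)\neq0$.
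\end{thm}

Neither dimension threshold can be lowered. Theorem \ref{sums} proves Conjecture \ref{Palis} for $Y=tX$ whenever $X$ is self-similar, incommensurable, and of dimension different from $1/2$. Theorem \ref{sums} is false without incommensurability, and Theorem \ref{projections} is false with $SO(2)$ in place of $O(2)$; see Remark \ref{sharp}.

Both theorems follow from a stability result. We call a linear functional $L$ on $\R^k$ \emph{stable} for a compact set $X$ if there is $\epsilon>0$ such that $F(X)$ contains an interval for every $C^1$ function $F$ satisfying $\|DF-L\|<\epsilon$ on the convex hull of $X$. The stable functionals form an open set which is invariant under non-zero scalars. A functional which is stable for a subset of $X$ is stable for $X$.

\begin{thm}\label{stable}
Let $X$ be the self-similar set of an IFS $\Phi$ on $\R^k$. Suppose that $G_\Phi$ is finite and $\dim_HX>1$. Then the stable functionals for $X$ form an open set of full Lebesgue measure. If $k=2$, the unstable directions form a closed set of Hausdorff dimension less than one.
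\end{thm}

\begin{cor}\label{applications}
\begin{enumerate}
\item Fix $r_i\in(0,1)$ with $\sum_{i\in\I}r_i>1$. The self-similar set of $\{r_ix+a_i\}_{i\in\I}$ contains an interval for all $(a_i)$ in an open subset of $\R^{\I}$ of full measure.
\item If $X\subseteq\R$ is any self-similar set with $\dim_HX>1/2$, then $\{xy:x,y\in X\}$ contains an interval.
\item Suppose $X\subseteq\R^2$ is self-similar, $\dim_HX>1$, and $G_\Phi$ is finite or contains a reflection. Then $\{|x-p|:x\in X\}$ contains an interval for every $p\in\R^2$.
\end{enumerate}
\end{cor}

Thus, in contrast with singularity, the absence of intervals is a nowhere dense phenomenon in these translation families. Two natural problems are not settled here. We do not prove Conjecture \ref{Palis} for sets with unrelated contraction ratios. Nor do we decide whether every IFS on $\R$ with $\sum r_i>1$ and no exact overlaps has an attractor containing an interval.

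\section{Proof of Theorem \ref{stable}}
The proof has two parts. First we show that if one projection of a homogeneous self-similar measure has a continuous density, then that projection is stable. Continuity of the density need not survive a perturbation. However, it implies an inequality between three scales which does survive, and which can be iterated. This inequality plays the role of the recurrent compact sets of \cite{MY}. We then use Bourgain's projection theorem to produce continuous densities.

\subsection{Preliminaries}
We write $N(A,\delta)$ for the least number of balls of radius $\delta$ needed to cover $A$, and $a\ll b$ for $a=O(b)$. We call an IFS \emph{homogeneous} if its maps have the form $\phi_i(v)=\rho v+v_i$ for a common $\rho\in(0,1)$. Its \emph{natural measure} is the self-similar measure with equal weights. We call an IFS \emph{strongly separated} if the sets $\phi_i(X)$ are pairwise disjoint.

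Besides classical projection theory \cite{Mat}, we use two deep results. The first is a special case of a theorem of Shmerkin \cite[Theorem 6.6]{Shm}. That theorem gives $L^q$ dimension one for every $q>1$, and the bound below follows by taking $q$ large.

\begin{thm}\label{Shmerkin}
Let $\mu$ be the natural measure of a homogeneous IFS on $\R$ with $\rho\,\#\I>1$. Suppose there is $C>0$ such that, for all large $m$, we have $|\phi_\a(0)-\phi_\b(0)|\geq\rho^{Cm}$ for all distinct $\a,\b\in\I^m$. Then for every $\epsilon>0$ we have $\mu(I)\ll_\epsilon|I|^{1-\epsilon}$ for all intervals $I$.
\end{thm}

The second is Bourgain's discretised projection theorem \cite{Bou}, in the form given by He \cite[Theorem 1]{He}. For $y\in[-1,1]$ let $P_y(\zeta,\tau)=\zeta-\tau y$.

\begin{thm}\label{Bourgain}
Given $0<\alpha<2$ and $\theta>0$, there is $\epsilon>0$ such that the following holds for small $\Delta$. Let $B\subseteq[0,1]^2$, and let $\sigma$ be a probability measure on $[-1,1]$. Suppose that $N(B,\Delta)\geq\Delta^{-\alpha+\epsilon}$, and that
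$$N(B\cap S,\Delta)\leq\Delta^{-\epsilon}r^\theta N(B,\Delta),\qquad \sigma(I)\leq\Delta^{-\epsilon}r^\theta$$
for all squares $S$ of side $r\geq\Delta$ and intervals $I$ of length $r\geq\Delta$. Then for all $y$ outside a set of $\sigma$-measure at most $\Delta^\epsilon$, we have $N(P_yB',\Delta)\geq\Delta^{-\alpha/2-\epsilon}$ for every $B'\subseteq B$ with $N(B',\Delta)\geq\Delta^\epsilon N(B,\Delta)$.
\end{thm}

We will use it through the following consequence.

\begin{lemma}\label{incidence}
Given $0<\beta<1$ and $u>0$, there is $\eta>0$ such that the following holds for small $\delta$. Let $W$ be a non-empty finite set, and for $w\in W$ let $y_w\in[-1,1]$ and $A_w\subseteq\R$. Suppose that for every interval $I$ with $\delta\leq|I|\leq1$,
$$\#\{w:y_w\in I\}\leq\delta^{-\eta}|I|^u\#W\quad\text{and}\quad \max_wN(A_w\cap I,\delta)\leq\delta^{-\eta}(|I|/\delta)^\beta.$$
Let $B$ be the set of $b\in[-1,1]^2$ such that $P_{y_w}b\in A_w$ for at least $\delta^\eta\#W$ indices $w$. Then $N(B,\delta)\leq\delta^{-2\beta+\eta}$.
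\end{lemma}

\begin{proof}
Let $\epsilon$ be given by Theorem \ref{Bourgain} for $\alpha=2\beta$ and $\theta=\min\{\beta,u\}$. We may decrease $\epsilon$ so that $\epsilon\leq\beta$. Put $\eta=\epsilon^2/30$.

If the lemma fails, then $B$ has a $\delta$-separated subset $B_0$ with more than $\delta^{-2\beta+\eta}$ points. Among axis parallel squares $S$ of side $r\in[\delta,2]$, choose one which maximises $\#(B_0\cap S)(\delta/r)^{2\beta-\epsilon}$. Put $\Delta=\delta/r$. The maximum is at least a constant multiple of $\delta^{-\epsilon+\eta}$, and $\#(B_0\cap S)\ll\Delta^{-2}$. Hence $\Delta\leq\delta^{\epsilon/3}$, and so $\delta^{-\eta}\leq\Delta^{-\epsilon/10}$.

Rescale $S$ to the unit square, and let $B_1$ be the image of $B_0\cap S$. Then $B_1$ is $\Delta$-separated and $N(B_1,\Delta)\geq\Delta^{-2\beta+\epsilon}$. By maximality, a square of side $r'\in[\Delta,1]$ contains at most $(r')^{2\beta-\epsilon}\#B_1$ of its points. So Theorem \ref{Bourgain} applies to $B_1$ and the distribution $\sigma$ of the $y_w$.

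By double counting, for at least $\frac12\delta^\eta\#W$ indices $w$, a proportion at least $\frac12\delta^\eta$ of the points $b\in B_0\cap S$ satisfy $P_{y_w}b\in A_w$. For such $w$, the corresponding subset $B'\subseteq B_1$ satisfies
$$N(P_{y_w}B',\Delta)\leq N(A_w\cap P_{y_w}S,\delta)\ll\Delta^{-\beta-\epsilon/10}.$$
This contradicts Theorem \ref{Bourgain}.
\end{proof}

The next lemma is a variant of an approximation argument from \cite{PS}. It is where we use reflections.

\begin{lemma}\label{subsystem}
Let $X$ be the self-similar set of an IFS $\Phi$ on $\R^k$. Suppose that $G_\Phi$ is finite, or that $k=2$ and $G_\Phi$ contains a reflection. Then for every $0<s<\dim_HX$, some finite family of the maps $\phi_\a$ is a strongly separated homogeneous IFS whose self-similar set has dimension greater than $s$.
\end{lemma}

\begin{proof}
Fix $s<s_1<s_2<\dim_HX$. For small $r$ we can find $r^{-s_2}$ points of $X$ at mutual distance greater than $2r\operatorname{diam}X$. For each point choose $\a$ such that $\phi_\a(X)$ contains it and $r\min_ir_i<r_\a\leq r$. These cylinders are disjoint and the words have length $O(\log(1/r))$.

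Words of length at most $n$ have only polynomially many linear parts. This is clear if $G_\Phi$ is finite. In the plane it holds because the angle of $O_\a$ is an integer combination of the angles of the $O_i$ with coefficients in $[-n,n]$. So some family $\mathcal A$ of at least $r^{-s_1}$ of our words has a common ratio and a common orthogonal part $O$.

If $G_\Phi$ is finite, let $\ell$ be the order of $O$. Otherwise some $O_i$ is a reflection. After appending $i$ to every word of $\mathcal A$ if necessary, we may assume that $O$ is a reflection, and we let $\ell=2$. In both cases the concatenations of $\ell$ words from $\mathcal A$ give a strongly separated homogeneous IFS. It has at least $r^{-\ell s_1}$ maps and its ratio is comparable to $r^\ell$. Its dimension exceeds $s$ when $r$ is small.
\end{proof}

\subsection{A criterion for stability}
Fix a smooth function $\psi\geq0$ with integral one, which vanishes outside $[-5,5]$ and is at least some $c_0>0$ on $[-4,4]$. Consider a homogeneous IFS on $\R^k$ with ratio $\rho$, self-similar set $E$, and natural measure $\nu$. After a translation we assume that $0\in E$. For a continuous $F:E\to\R$ let
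$$f_n^F(z)=\rho^{-n}\int\psi\big(\rho^{-n}(z-F(v))\big)\,d\nu(v).$$
For $\a\in\I^m$ let $F_\a(v)=\rho^{-m}(F(\phi_\a(v))-F(\phi_\a(0)))$. Self-similarity gives
\begin{equation}\label{renormalisation}
f^F_{m+n}(z)=\frac{\rho^{-m}}{(\#\I)^m}\sum_{\a\in\I^m}f_n^{F_\a}\Big(\rho^{-m}\big(z-F(\phi_\a(0))\big)\Big).
\end{equation}
If $L$ is linear and $\|DF-L\|\leq\epsilon$ on the convex hull of $E$, then the mean value theorem gives
\begin{equation}\label{close}
\sup_E|F_\a-L|\leq\epsilon\operatorname{diam}E\qquad\text{for every word }\a.
\end{equation}

\begin{prop}\label{criterion}
If the image $L\nu$ of $\nu$ under a linear functional $L$ has a continuous density, then $L$ is stable for $E$.
\end{prop}

\begin{proof}
Rescale $L$ so that $L(E)\subseteq[-1,1]$. The functions $f_n^L$ converge uniformly. So we can fix $n$ with $5\rho^n\leq1/2$ and $\|f^L_{2n}-f^L_n\|_\infty<c_0/4$. There is then $\epsilon_0\in(0,1/2)$ such that $\|f^G_{2n}-f^G_n\|_\infty<c_0/4$ whenever $\sup_E|G-L|\leq\epsilon_0$. For such $G$, the functions $f_n^G$ and $f_{2n}^G$ vanish outside $[-2,2]$, while $f_0^G\geq c_0$ on $[-2,2]$. Therefore
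\begin{equation}\label{three scales}
|f_{2n}^G(z)-f_n^G(z)|\leq\tfrac14f_0^G(z)\qquad\text{for all }z\in\R.
\end{equation}

Now suppose that $\|DF-L\|<\epsilon_0/\operatorname{diam}E$ on the convex hull of $E$, and put $h_j=f^F_{jn}$. By \eqref{close}, inequality \eqref{three scales} holds for every $G=F_\a$. Summing over $\a\in\I^{jn}$ and using \eqref{renormalisation}, we obtain
\begin{equation}\label{iterate}
|h_{j+2}-h_{j+1}|\leq\tfrac14h_j\qquad\text{for all }j\geq0.
\end{equation}

Let $V=\{z:h_1(z)>h_0(z)/2\}$. This set is open, and it is non-empty because $h_0$ and $h_1$ both have integral one. If $h_{j+1}(z)>h_j(z)/2$, then \eqref{iterate} gives
$$h_{j+2}(z)\geq h_{j+1}(z)-\tfrac14h_j(z)>\tfrac12h_{j+1}(z).$$
By induction, $h_j(z)>0$ for all $z\in V$ and $j\geq1$. Thus each $z\in V$ lies within $5\rho^{jn}$ of the compact set $F(E)$ for every $j$. Hence $V\subseteq F(E)$.
\end{proof}

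\subsection{Continuous densities}
\begin{prop}\label{density}
Let $\nu$ be the natural measure of a strongly separated homogeneous IFS on $\R^2$ whose self-similar set $E$ has dimension greater than one. Then, outside a set of directions of Hausdorff dimension less than one, the projection of $\nu$ has a continuous density.
\end{prop}

We first fix some notation. Write $\dim_HE=1+u$, so that $0<u\leq1$ and $\#\I=\rho^{-1-u}$. We may assume that $0\in E\subseteq[-1/2,1/2]^2$. Since we can exchange the coordinates, it is enough to consider $\pi_t(x,y)=x+ty$ for $t\in[-1,1]$. We say that a property holds for \emph{typical} $t$ if it fails only on a set of Hausdorff dimension less than one.

Put $(x_\a,y_\a)=\phi_\a(0)$, $\mu_t=\pi_t\nu$, and $g_{n,t}=f^{\pi_t}_{n+1}-f^{\pi_t}_n$. Each $g_{n,t}$ vanishes outside $[-6,6]$. By \eqref{renormalisation},
\begin{equation}\label{recursion}
g_{m+n,t}(z)=\rho^{um}\sum_{\a\in\I^m}g_{n,t}(z_\a),\qquad z_\a:=\rho^{-m}(z-x_\a-ty_\a).
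\end{equation}
Let
$$M_m(t)=\rho^{um}\sup_z\#\{\a\in\I^m:|x_\a+ty_\a-z|\leq\rho^m\}.$$
If $|t-t_0|\leq\rho^n$, then every interval of length $10\rho^n$ has $\mu_t$-measure $O(\rho^nM_n(t_0))$. For such $t$ it follows that
\begin{equation}\label{bounds}
|g_{n,t}|\ll M_n(t_0),\qquad|\partial_zg_{n,t}|+|\partial_tg_{n,t}|\ll\rho^{-n}M_n(t_0).
\end{equation}

\begin{lemma}\label{typical}
\begin{enumerate}
\item For typical $t$ and all large $m$, the numbers $x_\a+ty_\a$, $\a\in\I^m$, are $\rho^{6m}$-separated.
\item For $t$ outside a set of Hausdorff dimension zero, $M_m(t)\leq\rho^{-o(m)}$.
\item For typical $t$ and all large $n$, $\|g_{n,t}\|_2^2\leq\rho^{un/4}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By strong separation, the points $\phi_\a(0)$, $\a\in\I^m$, are $c\rho^m$-separated for some $c>0$. Let $C\geq6$. The set of $t$ for which two of their projections are within $\rho^{Cm}$ is then covered by $\rho^{-4m}$ intervals of length $O(\rho^{(C-1)m})$. So the set of $t$ for which this happens infinitely often has dimension at most $4/(C-1)$. Taking $C=6$ proves the first statement.

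Letting $C\to\infty$ shows that Theorem \ref{Shmerkin} applies to $\mu_t$ outside a set of dimension zero. Each word counted in $M_m(t)$ contributes mass $\rho^{(1+u)m}$ to $[z-2\rho^m,z+2\rho^m]$. The second statement follows.

For the third we use the classical energy estimate. Put $\chi(z)=\rho^{-1}\psi(z/\rho)-\psi(z)$. This function has integral zero, so $|\widehat\chi(\xi)|^2\ll|\xi|^{u/2}$. Hence
$$\int_{-1}^1\|g_{n,t}\|_2^2\,dt=\int_{-1}^1\!\int_\R|\widehat\nu(\xi,t\xi)\widehat\chi(\rho^n\xi)|^2\,d\xi\,dt\ll\rho^{un/2}\int_{\R^2}|\widehat\nu(\omega)|^2|\omega|^{u/2-1}\,d\omega.$$
The last integral is a multiple of the $(1+u/2)$-energy of $\nu$, which is finite. The function $t\mapsto\|g_{n,t}\|_2^2$ has Lipschitz constant $O(\rho^{-3n})$. So if it exceeds $\rho^{un/4}$ at one point of an interval of length $\rho^{4n}$, it exceeds $\frac12\rho^{un/4}$ on the whole interval, for large $n$. The set where it exceeds $\rho^{un/4}$ is therefore covered by $O(\rho^{-4n+un/4})$ such intervals. The set of $t$ for which this happens infinitely often has dimension at most $1-u/16$.
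\end{proof}

Call $\kappa\in(0,1]$ \emph{admissible} if there is $q\geq1$ such that
$$\sup_n\rho^{-\kappa n}\|g_{n,t}\|_q^q<\infty\qquad\text{for typical }t.$$
Informally, the set where $g_{n,t}$ is large has codimension at least $\kappa$. By Lemma \ref{typical}, $u/4$ is admissible. We will push $\kappa$ up to one, and then show that this set is empty.

Let $\kappa$ be admissible with exponent $q$, and let $\gamma\in(0,1)$. For $n\in\N$ put $Q=\rho^{-\gamma n}$. Call $t$ \emph{$n$-regular} if
$$M_j(t)\leq Q\quad\text{and}\quad\|g_{j,t}\|_q^q\leq Q\rho^{\kappa j}\qquad\text{for }0\leq j\leq n.$$
A typical $t$ is $n$-regular for all large $n$. In the estimates for regular parameters below, the implied constants do not depend on $t$ or $n$.

\begin{lemma}\label{regular}
Let $n$ be large in terms of $q$ and $\gamma$, let $t$ be $n$-regular, and let $n=m+l$ with $m,l\geq0$. Put $A(t)=\{z:|g_{l,t}(z)|\geq Q^{-4}\}$.
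\begin{enumerate}
\item If $|g_{n,t}(z)|\geq Q^{-1}$, then $|g_{l,t}(z_\a)|\geq Q^{-3}$ for at least $Q^{-3}\rho^{-um}$ words $\a\in\I^m$.
\item If $I$ is an interval with $\rho^l\leq|I|\leq1$, then $N(A(t)\cap I,\rho^l)\leq Q^{5q+8}(|I|/\rho^l)^{1-\kappa}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Expand $g_{n,t}(z)$ over $\I^m$ using \eqref{recursion}. There are $O(Q\rho^{-um})$ non-zero terms. Those with $|g_{l,t}(z_\a)|<Q^{-3}$ contribute $O(Q^{-2})$ in total. By \eqref{bounds}, each remaining term contributes $O(Q\rho^{um})$. This proves the first statement.

For the second, choose $0\leq j\leq l$ with $\rho^{j+1}<|I|\leq\rho^j$, and let $I'$ be the $\rho^l$-neighbourhood of $I$. Expand $g_{l,t}$ over $\I^j$. Only $O(Q\rho^{-uj})$ terms are non-zero somewhere on $I'$, so Minkowski's inequality gives
$$\int_{I'}|g_{l,t}|^q\ll Q^q\rho^j\|g_{l-j,t}\|_q^q\leq Q^{q+1}\rho^{j+\kappa(l-j)}.$$
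By \eqref{bounds}, each point of $A(t)$ is the centre of an interval of length $Q^{-6}\rho^l$ on which $|g_{l,t}|\geq\frac12Q^{-4}$. So a $\rho^l$-separated subset of $A(t)\cap I$ has $O(Q^{5q+7}\rho^{-(1-\kappa)(l-j)})$ elements.
\end{proof}

\begin{proof}[Proof of Proposition \ref{density}]
Let $\kappa^*$ be the supremum of the admissible numbers.\\

\noindent\textbf{Improving the exponent.}
We claim that $\kappa^*=1$. Suppose not, and put $\beta=1-\kappa^*\in(0,1)$. Let $\eta$ be given by Lemma \ref{incidence} for $\beta$ and $u$. Choose an admissible $\kappa\geq\kappa^*-\eta/2$, with exponent $q$. For large $n$ put
$$l=\lfloor n/2\rfloor,\qquad m=n-l,\qquad\delta=\rho^l.$$
Choose $\gamma$ so small that $Q^{5q+8}\leq\delta^{-\eta/2}$ for all large $n$. We estimate the size of
$$\Omega_n=\{(t,z):t\text{ is $n$-regular and }|g_{n,t}(z)|\geq Q^{-1}\}.$$

Cover $[-1,1]\times[-6,6]$ by $O(Q^6\delta^{-2})$ rectangles with side $Q^{-6}\rho^m$ in $t$ and side $\rho^m$ in $z$. Let $R$ be one of them, and suppose it contains a point $(t_0,z_0)\in\Omega_n$. For $\a\in\I^m$ put $c_\a=\rho^{-m}(z_0-x_\a-t_0y_\a)$, and let $W=\{\a\in\I^m:|c_\a|\leq8\}$. Regularity and Lemma \ref{regular} give
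\begin{equation}\label{size}
Q^{-3}\rho^{-um}\leq\#W\ll Q\rho^{-um}.
\end{equation}

We first check that the numbers $y_\a$, $\a\in W$, do not concentrate. Let $|I|=\rho^j$ with $0\leq j\leq m$. The points $\phi_\a(0)$ with $\a\in W$ and $y_\a\in I$ lie in a ball of radius $O(\rho^j)$. By strong separation, these words have $O(1)$ different prefixes of length $j$. Each prefix has $O(M_{m-j}(t_0)\rho^{-u(m-j)})$ continuations in $W$. Together with \eqref{size}, this gives
\begin{equation}\label{nonconcentration}
\#\{\a\in W:y_\a\in I\}\leq Q^5|I|^u\#W\qquad\text{whenever }\delta\leq|I|\leq1.
\end{equation}

Now take $(t,z)\in\Omega_n\cap R$. Write $t=t_0+\rho^m\tau$ and $z=z_0+\rho^m\zeta$, so that $|\tau|\leq Q^{-6}$ and $|\zeta|\leq1$. Then
$$z_\a=c_\a+P_{y_\a}(\zeta,\tau).$$
By Lemma \ref{regular}, at least $Q^{-3}\rho^{-um}$ words satisfy $|g_{l,t}(z_\a)|\geq Q^{-3}$. These words lie in $W$ because $|z_\a|\leq6$. Since $m\geq l$, \eqref{bounds} gives $|g_{l,t}-g_{l,t_0}|\ll Q^{-5}$. So these words also satisfy $z_\a\in A(t_0)$. Consequently
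$$P_{y_\a}(\zeta,\tau)\in A(t_0)-c_\a$$
for at least $Q^{-5}\#W$ words $\a\in W$.

By \eqref{nonconcentration}, the second part of Lemma \ref{regular}, and our choices of $\kappa$ and $\gamma$, Lemma \ref{incidence} applies with $A_\a=A(t_0)-c_\a$. It shows that the possible points $(\zeta,\tau)$ are covered by $\delta^{-2\beta+\eta}$ balls of radius $\delta$. Undoing the rescaling and summing over $R$, we find that the number of grid squares of side $\rho^n$ which meet $\Omega_n$ is
$$O(Q^6\delta^{-2-2\beta+\eta})=O(\rho^{-(1+\beta-\eta/4)n}).$$

Thus only $O(\rho^{-(1-\eta/8)n})$ columns of the grid contain more than $\rho^{-(\beta-\eta/8)n}$ of these squares. A typical $t$ belongs to such a column for only finitely many $n$. So for typical $t$ and large $n$, the set $\{z:|g_{n,t}(z)|\geq\rho^{\gamma n}\}$ has measure at most $\rho^{(\kappa^*+\eta/8)n}$. Also $\|g_{n,t}\|_\infty\leq\rho^{-o(n)}$ by \eqref{bounds} and Lemma \ref{typical}. With $q'=2/\gamma$ we obtain
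$$\|g_{n,t}\|_{q'}^{q'}\leq12\rho^{2n}+\rho^{(\kappa^*+\eta/8)n-o(n)}.$$
Hence $\min\{1,\kappa^*+\eta/9\}$ is admissible. This contradiction proves the claim.\\

\noindent\textbf{Uniform decay.}
Now choose an admissible $\kappa\geq1-u/20$, with exponent $q$, and choose $\gamma$ with $(5q+11)\gamma<u/20$. Let $t$ be typical and $n$ large. Put $m=\lfloor n/8\rfloor$ and $l=n-m$.

Suppose that $|g_{n,t}(z)|\geq Q^{-1}$ for some $z$. By Lemma \ref{typical}, the points $z_\a$, $\a\in\I^m$, are $\rho^{5m}$-separated. As $l\geq7m$, no ball of radius $\rho^l$ contains two of them. The two parts of Lemma \ref{regular} therefore give
$$Q^{-3}\rho^{-um}\leq N(A(t),\rho^l)\ll Q^{5q+8}\rho^{-un/20}.$$
This implies $\rho^{-un/8}\ll\rho^{-un/10}$, which is false for large $n$. Hence $\|g_{n,t}\|_\infty\leq\rho^{\gamma n}$ for all large $n$. It follows that $f_n^{\pi_t}$ converges uniformly, and its limit is a continuous density for $\mu_t$.
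\end{proof}

\subsection{Completing the proof}
By Lemma \ref{subsystem} we may assume that $\Phi$ is homogeneous and strongly separated. When $k=2$, Theorem \ref{stable} now follows from Propositions \ref{criterion} and \ref{density}.

Let $k>2$. By the Marstrand--Mattila projection theorem \cite{Mat}, for almost every pair of functionals $\Pi=(L_1,L_2)$ we have $\dim_H\Pi X=\min\{2,\dim_HX\}>1$. The set $\Pi X$ is the self-similar set of the projected homogeneous IFS. By Lemma \ref{subsystem}, there is a family of words of equal length for which the projected maps are strongly separated and generate a set of dimension greater than one. Let $E\subseteq X$ and $\nu$ be the self-similar set and natural measure generated by these words in $\R^k$.

Proposition \ref{density}, applied to $\Pi\nu$, shows that $(L_1+tL_2)\nu$ has a continuous density for almost every $t$. By Proposition \ref{criterion}, $L_1+tL_2$ is then stable for $E$, and hence for $X$. Fubini's theorem shows that the open set of stable functionals has full measure.\qed

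\section{Proofs of Theorems \ref{sums} and \ref{projections} and Corollary \ref{applications}}
As in the dimension arguments of \cite{PS,HS}, we use irrationality to move a given direction into an open set of good directions. In our case this is done once, by the choice of an initial cylinder. The homogeneous subsystem keeps the direction fixed from then on.

\begin{proof}[Proof of Theorem \ref{sums}]
By Lemma \ref{subsystem}, $X$ contains a strongly separated homogeneous self-similar set $X_0$ with $k\dim_HX_0>1$. Apply Theorem \ref{stable} to $E=X_0^k$. For each of the $2^k$ sign patterns, choose a stable functional whose coefficients are non-zero and have those signs. There is $\epsilon\in(0,1)$ such that, if $L=(\ell_1,\ldots,\ell_k)$ is any of these functionals and $|\partial_iG/\ell_i-1|<\epsilon$ on the convex hull of $E$ for all $i$, then $G(E)$ contains an interval.

Let $J$ be the convex hull of $X$. Choose words $\a_i$ with $x_i\in\phi_{\a_i}(X)$, so long that $|\partial_jF/\partial_jF(x)-1|<\epsilon/3$ on $\prod_i\phi_{\a_i}(J)$ for all $j$. Put $d_i=r_{\a_i}O_{\a_i}\partial_iF(x)$, and let $L$ be the chosen functional with the same signs as $(d_1,\ldots,d_k)$.

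Say that $\log r_1/\log r_2$ is irrational. Then the gaps between consecutive elements of $\{2p\log r_1+2q\log r_2:p,q\in\N\}$ tend to zero. So for small $c>0$ there are words $\b_i$ with $O_{\b_i}=1$ and
$$\left|\frac{d_ir_{\b_i}}{c\,\ell_i}-1\right|<\frac{\epsilon}{3}\qquad\text{for }1\leq i\leq k.$$
The function
$$G(v)=c^{-1}F\big(\phi_{\a_1\b_1}(v_1),\ldots,\phi_{\a_k\b_k}(v_k)\big)$$
satisfies $|\partial_iG/\ell_i-1|<\epsilon$ on $J^k$. Hence $G(E)$ contains an interval. So does $F(X^k)$, which contains $cG(E)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{projections}]
A dense subgroup of $O(2)$ contains a reflection. By Lemma \ref{subsystem} and Theorem \ref{stable}, there is a functional $L$ of norm one which is stable for $X$, say with constant $\epsilon$. We may assume that $\|DF(x)\|=1$.

Choose $\a$ with $x\in\phi_\a(X)$, so long that $\|DF-DF(x)\|<\epsilon/2$ on the convex hull of $\phi_\a(X)$. A closed subsemigroup of a compact group is a group, so the maps $O_\b$ are dense in $O(2)$. Choose $\b$ with $\|DF(x)O_\a O_\b-L\|<\epsilon/2$. Then $G=r_{\a\b}^{-1}F\circ\phi_{\a\b}$ satisfies $\|DG-L\|<\epsilon$ on the convex hull of $X$. Thus $G(X)$, and hence $F(X)$, contains an interval.
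\end{proof}

\begin{proof}[Proof of Corollary \ref{applications}]
For the first statement, write $a_i=(1-r_i)b_i$. If $r_i+r_j\geq1$ for some $i\neq j$, then the self-similar set contains the interval between $b_i$ and $b_j$, and we only need $b_i\neq b_j$. Otherwise consider the maps $v\mapsto r_iv+(1-r_i)e_i$ on $\R^\I$, where $(e_i)$ is the standard basis. They send the standard simplex to disjoint subsets of itself, so their self-similar set has dimension greater than one. The set in question is its image under $v\mapsto\sum b_iv_i$, and Theorem \ref{stable} applies.

For the other statements, Lemma \ref{subsystem} gives a strongly separated homogeneous set $E$ of dimension $1+u>1$, contained in $X\times X$ and in $X$ respectively. Fix $p\in\R^2$, and let $\Theta$ be the set of directions of the vectors $v-p$ for $v\in E\setminus\{p\}$. We claim that $\dim_H\Theta=1$. The argument is a known one, see \cite{HS,Bar}, and we include it in the notation of Section 2.3.

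Polar coordinates show that $\dim_H\Theta\geq u>0$. The gradient of the angle function about $p$ is perpendicular to $v-p$. By Lemma \ref{typical}, after exchanging the coordinates if necessary, there is therefore a point of $E$ where its derivative is a multiple of some $\pi_t$ with $M_m(t)\leq\rho^{-o(m)}$. Fix a large $m$. Restrict the angle function to a small cylinder containing this point, and rescale. By \eqref{close}, we obtain a function $G$ with $\sup_E|G_\b-\pi_t|\leq\rho^m$ for every word $\b$.

Fix $z$, and call $\a\in\I^{jm}$ relevant if $|G(\phi_\a(0))-z|\leq3\rho^{jm}$. The prefix of length $(j-1)m$ of a relevant word is relevant. Given that prefix, the final block $\a'\in\I^m$ has $\pi_t\phi_{\a'}(0)$ in a fixed interval of length $8\rho^m$. So there are at most $(4M_m(t)\rho^{-um})^j$ relevant words in $\I^{jm}$, and
$$G\nu([z-\rho^{jm},z+\rho^{jm}])\leq(4M_m(t)\rho^m)^j.$$
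The mass distribution principle now proves the claim on letting $m\to\infty$.

The gradient of $F(v)=|v-p|$ is parallel to $v-p$. The gradient of $F(x,y)=xy$ is $(y,x)$, and for this function we use the claim with $p=0$. In both cases the directions of $DF$ on $E$ form a set of dimension one. By Theorem \ref{stable}, $DF(v)$ is stable for $E$ at some $v\in E$. Applying stability to $\rho^{-n}F\circ\phi_\a$, where $\a\in\I^n$, $v\in\phi_\a(E)$ and $n$ is large, shows that $F(E)$ contains an interval.
\end{proof}

\begin{remark}\label{sharp}
The arithmetic hypotheses cannot be omitted. The set $X$ of numbers in $[0,1]$ with base $6$ digits in $\{0,1,2\}$ has dimension greater than $1/2$, but $X+X$ has measure zero.

For Theorem \ref{projections}, let $b=(2+i)^\ell$ with $\ell$ large. Consider the maps $z\mapsto(z+d)/b$ on $\mathbb C$, where $d\in\Z[i]$ and $|d|\leq|b|/10$. Their rotations generate a dense subgroup of $SO(2)$. Their self-similar set $X$ lies in the disc $|z|\leq1/5$, so the system is strongly separated and $\dim_HX>1$. We have $b^nX\subseteq\Z[i]+X$. Hence, if a unit vector $w$ satisfies
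$$\big|w-b^n/|b|^n\big|<|b|^{-n},$$
then the projection $\operatorname{Re}(wX)$ is disjoint from $|b|^{-n}(\Z+1/2)$. A residual set of $w$ satisfies this inequality for infinitely many $n$, and the corresponding projections contain no interval. So Liouville-type directions can destroy every interval, even though they do not affect the dimension in Theorem \ref{dimension}. Resonances of this kind were used for measures in \cite{NPS,Rap}.
\end{remark}

\begin{remark}
Theorem \ref{sums} also holds for $X_1\times\cdots\times X_k$ in place of $X^k$, if the $X_j$ come from strongly separated systems with the same incommensurable linear parts and arbitrary translations, and $k\dim_HX_1>1$. Indeed, the words supplied by Lemma \ref{subsystem} for $X_1$ give a strongly separated homogeneous subsystem with the same ratio and dimension in every $X_j$. The rest of the proof is unchanged.
\end{remark}

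\end{document}
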